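# Doubly Robust Inference with the Lasso without Sample Splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how much sparsity a doubly robust estimator needs when its outcome regression is fitted by the Lasso on the full sample. For general designs, existing theory requires the number $s$ of relevant regressors to be of smaller order than $n^{1/2}$, and turns to cross-fitting beyond that point. We show that the correct threshold is $n^{2/3}$, up to logarithmic factors. Below it, the full-sample estimator is asymptotically normal and the usual confidence interval is valid, under the product-rate condition familiar from cross-fitting. The result covers average treatment effects and partially linear models. It allows linear or logistic Lasso fits, non-Gaussian regressors, heteroskedastic or discrete errors, and approximate sparsity. Above the threshold, we give a design in which the full-sample estimator is not $\sqrt n$-consistent although the propensity score is known.

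**Keywords:** Average treatment effect, Cross-fitting, Double machine learning, Lasso, Own-observation bias

**JEL codes:** C14, C21, C55

## 1 Introduction

Doubly robust estimators combine an outcome regression with a propensity score or a similar weight. Suppose that the two functions are approximated by $s$ and $s_\pi$ terms of a dictionary of size $p$, and let $L=\log(p\vee n)$. If they are fitted on one part of the sample and evaluated on another, the product condition $ss_\pi L^2=o(n)$ suffices for $\sqrt n$ inference (Chernozhukov et al., 2018). If one sample serves both purposes, the standard theory also requires
$$s^2L^2=o(n),\tag{1.1}$$
however accurate the propensity score may be. The extra condition controls a remainder caused by overfitting, and it is a main argument for cross-fitting the Lasso. To our knowledge, it has remained open outside Gaussian designs whether the estimator really needs (1.1).

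We show that it does not. For a bounded sub-Gaussian dictionary, (1.1) can be replaced by
$$s^3L^3=o(n^2).\tag{1.2}$$
Dropping sub-Gaussianity in the linear case costs only logarithms. Neither the estimator nor its standard error needs modification. Conversely, the result fails in a simple design unless $s^3L=o(n^2)$. The exponent $2/3$ is therefore exact.

Two lines of work treat full-sample estimators. The first bounds the remainder uniformly over sparse fits; see Belloni, Chernozhukov and Hansen (2014), van de Geer et al. (2014), Zhang and Zhang (2014), and Belloni et al. (2017). This leads to (1.1). The second uses algorithmic stability. Chen, Syrgkanis and Austern (2022) require the effect of one observation on the fit to be $o(n^{-1/2})$. For the Lasso, the effect of an observation on its own fitted value is typically of order $s/n$, so this route also stops at $n^{1/2}$. Newey and Robins (2018) and Cattaneo, Jansson and Ma (2019) analyze the resulting own-observation bias for least squares.

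Sharper results are known for Gaussian regressors (Wager et al., 2016; Javanmard and Montanari, 2018). The closest is due to Bellec and Zhang (2022). In a sparse linear model with Gaussian design and independent Gaussian noise, they show that the debiased Lasso with the ideal score is efficient for $s\ll n^{2/3}$ and can fail for $s\gg n^{2/3}$. The exponent first appeared for the Lasso in their work, and our counterexample adapts their bias mechanism to a binary treatment. Our contribution is the positive result. It needs no Gaussian structure and no independence between errors and regressors. It allows approximation error and a logistic link, and it applies to a general class of functionals.

The proof multiplies the gains from stability and from uniform convergence. Stability makes each own-observation effect of order $s/n$. An exact identity expresses the mean of this effect as the difference between the responses of the fit to a perturbation at an in-sample point and at a fresh point. These responses form a class of low entropy, which supplies a further factor $(sL/n)^{1/2}$.

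Section 2 describes the model. Sections 3 and 4 treat estimation and inference, Section 5 shows that the threshold is sharp, and Section 6 concludes. Appendix A proves the theorems and Appendix B the lemmas.

We write $\mathbb P_t$ for the average over the first $t$ observations and $\|f\|_n^2=\mathbb P_nf^2$. The $L^q$ norm is $\|\cdot\|_q$, with $\|\cdot\|_\infty$ the supremum norm. For vectors, $|\cdot|$, $|\cdot|_1$ and $|\cdot|_\infty$ are the usual norms, and $|\cdot|_0$ counts nonzero entries. The distribution of the data may change with $n$. Positive constants $c,C$, and those implicit in $\lesssim$, do not depend on $n$. We abbreviate "with probability approaching one" to w.p.a.1, and set
$$\lambda=(L/n)^{1/2},\qquad a=(sL/n)^{1/2}.$$

## 2 Model and Parameters of Interest

We observe $n$ i.i.d. copies of $(Y,W)$. Let $\mu(W)=\mathbb E[Y|W]$, $\varepsilon=Y-\mu(W)$ and $\sigma^2(W)=\mathbb E[\varepsilon^2|W]$. Given a dictionary $Z=Z(W)\in\mathbb R^p$, write
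$$\mu(W)=\Lambda(Z'\beta)+r(W),$$
where $\Lambda$ is the identity or the logistic distribution function. Let $\omega=\Lambda'(Z'\beta)$, which equals one in the linear case. Put $\Sigma=\mathbb E[\omega ZZ']$ and $\hat\Sigma=\mathbb P_n[\omega ZZ']$.

**Assumption 1.**

1. $\sigma^2(W)\ge c$ and $\mathbb E[\varepsilon^4|W]\le C$.
2. $\beta$ vanishes outside a set $S$ of size $s\geq 1$, $\|r\|_2\le Ca$, and $\|r\|_\infty\le C$.
3. $\max_j\|Z_j\|_\infty\le\zeta$ for some $\zeta=\zeta_n\ge1$, and the eigenvalues of $\Sigma$ lie in $[c,C]$.
4. In the logistic case, $\omega\ge c$ and $Z$ is sub-Gaussian: $\|Z'v\|_q\le C\sqrt q\,|v|$ for all $v$ and all $q\ge2$.

Assumption 1.2 is the usual approximate sparsity condition. We impose no minimal signal strength and no condition for consistent variable selection. Neither $Z$ nor $\varepsilon$ needs a density.

We consider two kinds of parameter.

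**Case I: linear functionals.** As in Chernozhukov, Newey and Singh (2022), let $\theta=\mathbb E\,m(W,\mu)$, where $m(W,f)$ is linear in $f$ and $\mathbb E\,m(W,f)=\mathbb E[\alpha(W)f(W)]$. We assume that $\|\alpha\|_\infty\le C$ and that $\|m(\cdot,f)\|_q\le C\|f\|_q$ for $2\le q\le\infty$. Define
$$\varphi=m(W,\mu)-\theta+\alpha\varepsilon,\qquad Qf=m(\cdot,f)-\alpha f.$$
For the average treatment effect, $W=(D,X)$ with $D$ binary, $\pi(X)=\mathbb E[D|X]$, and
$$m(W,f)=f(1,X)-f(0,X),\qquad \alpha=\frac D{\pi(X)}-\frac{1-D}{1-\pi(X)}.$$
The conditions then follow from overlap, $c\le\pi(X)\le1-c$.

**Case II: the partially linear model.** Here $W=(D,X)$ and $\mu(W)=\theta D+\gamma(X)$. The link is the identity, and $Z$ consists of $D$ and functions of $X$. Let $V=D-\mathbb E[D|X]$, and assume $|D|\le C$ and $\mathbb EV^2\ge c$. Define
$$\varphi=\frac{V\varepsilon}{\mathbb EV^2},\qquad Qf=V\Big(f-D\,\frac{\mathbb E[Vf]}{\mathbb EV^2}\Big).$$

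In both cases $Q$ is a linear map from functions of $W$ to functions of $W$, with
$$\mathbb E\,Qf=0,\qquad \|Qf\|_q\le C\|f\|_q\quad(2\le q\le\infty).\tag{2.1}$$

## 3 Estimation

Both stages use all $n$ observations.

### 3.1 The First Stage Estimation

Let $\hat\mu=\Lambda(Z'\hat\beta)$, where
$$\hat\beta\in\arg\min_b\ \mathbb P_n\Big[\int_0^{Z'b}\Lambda(x)\,dx-YZ'b\Big]+\sum_{j=1}^p\hat\lambda_j|b_j|.$$
This is the least squares or logistic Lasso. Denote its score by $G=\mathbb P_n[\varepsilon Z]$.

**Assumption 2.** There are nonrandom numbers $\rho=\rho_n\ge\zeta a$ and $\lambda_j\in[0,C\lambda]$ such that:

1. The largest operator norm of a principal submatrix of $\hat\Sigma-\Sigma$ of order at most $2s$ is $O_p(\rho)$.
2. $\lambda_j\ge c\lambda$ for $j\notin S$, and $\max_j|\hat\lambda_j-\lambda_j|=O_p(\rho\lambda)$.
3. W.p.a.1, $G$ belongs to the box
$$\mathcal B=\{g:\ |g_j|\le(1-c)\lambda_j\text{ for }j\notin S,\quad |g_j|\le C\lambda\text{ for }j\in S\}.$$

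**Assumption 3.** $\sqrt n\,\rho^3\to0$.

Assumption 2.3 is the standard requirement that the penalty dominate the score (Bickel, Ritov and Tsybakov, 2009; Belloni et al., 2012). Assumption 2.2 permits estimated penalty loadings. It also permits an unpenalized intercept or treatment coefficient, which is then included in $S$.

If $Z$ is sub-Gaussian, Bernstein's inequality and a net argument give Assumption 2.1 with $\rho=\zeta a$. For bounded $\zeta$, Assumption 3 is then (1.2). Without sub-Gaussianity, the sparse covariance bound of Rudelson and Vershynin (2008) gives Assumption 2.1 with $\rho=\zeta a\log^{3/2}n$, provided this tends to zero.

**Theorem 3.1.** *Under Assumptions 1–3, for every linear map $Q$ satisfying (2.1),*
$$\mathbb P_n\,Q(\hat\mu-\mu)=O_p\big(\rho^{3/2}n^{-1/4}\big)=o_p(n^{-1/2}).$$

The left side is the remainder that cross-fitting is designed to remove. The usual uniform bound on it is of order $sL/n$, which exceeds $n^{-1/2}$ once $sL\gg\sqrt n$. Theorem 3.1 shows that the Lasso fit does not attain this bound in that range.

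### 3.2 The Second Stage Estimation

Let $\hat\alpha$ and $\hat V$ estimate $\alpha$ and $V$. In Case II, let $\hat\gamma$ be $\hat\mu$ with the term in $D$ removed. The estimators are
$$\hat\theta=\mathbb P_n[m(W,\hat\mu)+\hat\alpha(Y-\hat\mu)]\quad\text{(Case I)},\qquad \hat\theta=\frac{\mathbb P_n[\hat V(Y-\hat\gamma)]}{\mathbb P_n[\hat VD]}\quad\text{(Case II)}.$$
The first includes augmented inverse probability weighting. The second is the debiased Lasso.

**Assumption 4.** In Case I, $\hat\alpha$ is computed from $W_1,\dots,W_n$ alone, $\max_i|\hat\alpha(W_i)|=O_p(1)$, and $\|\hat\alpha-\alpha\|_n=o_p((sL)^{-1/2})$. In Case II, the same conditions hold for $\hat V$ and $V$.

The last requirement makes the product of the two in-sample errors $o_p(n^{-1/2})$. If the error of $\hat\alpha$ is of order $(s_\pi L/n)^{1/2}$, it reads $ss_\pi L^2=o(n)$. No entropy or stability condition is imposed on $\hat\alpha$.

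**Theorem 3.2.** *Under Assumptions 1–4, in both cases,*
$$\sqrt n(\hat\theta-\theta)=\sqrt n\,\mathbb P_n\varphi+o_p(1).$$

## 4 Inference

Let $\hat v^2=\mathbb P_n\hat\varphi^2$, where
$$\hat\varphi=m(W,\hat\mu)-\hat\theta+\hat\alpha(Y-\hat\mu)\quad\text{(Case I)},\qquad\hat\varphi=\frac{\hat V(Y-\hat\theta D-\hat\gamma)}{\mathbb P_n[\hat VD]}\quad\text{(Case II)}.$$

**Theorem 4.1.** *Under Assumptions 1–4, if $\mathbb E\varphi^2\ge c$ and $\mathbb E\varphi^4\le C$, then $\sqrt n(\hat\theta-\theta)/\hat v$ converges in distribution to $N(0,1)$.*

The usual Wald interval thus has its nominal asymptotic coverage along every sequence of distributions satisfying the assumptions.

## 5 Sharpness of the Sparsity Condition

Let $k=s-2$, and let $B,\varepsilon,\xi_1,\dots,\xi_{p-2}$ be independent random signs. Set
$$X_j=\xi_j+k^{-1/2}B\quad(j\le k),\qquad X_j=\xi_j\quad(j>k).$$
For $k\geq 2$, the variable $B$ is a function of $X$. Given $(X,\varepsilon)$, let $D$ be Bernoulli with mean $\pi(X)=1/2+B/4$, and let
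$$Y=\theta D+\sum_{j\le k}X_j+\varepsilon.$$
The parameter $\theta$ is both the average treatment effect and the partially linear coefficient. We use the linear Lasso with $Z=(1,D,X')'$. The first two coefficients are unpenalized, and the others have penalty $4\lambda$. We take $\hat\alpha=\alpha$ and $\hat V=V$.

**Theorem 5.1.** *Suppose that $s\le p$, $s/\sqrt n\to\infty$ and $sL/n\to0$. This design satisfies Assumptions 1, 2 and 4 with $\rho=2a$. In both cases,*
$$\sqrt n(\hat\theta-\theta)=\sqrt n\,\mathbb P_n\varphi+\Big(\frac{16}7+o_p(1)\Big)\frac{(s^3L)^{1/2}}n+o_p(1).$$

Hence the conclusion of Theorem 3.2 fails in this design unless $s^3L=o(n^2)$. If $s^3L/n^2\to\infty$, the estimator is not $\sqrt n$-consistent. The cross-fitted estimator remains asymptotically normal, because the propensity score is known and $\hat\mu$ is consistent.

## 6 Conclusion

For Lasso outcome regressions, cross-fitting can be omitted up to sparsity $n^{2/3}$, and in general no further. For bounded sub-Gaussian dictionaries, our necessary and sufficient bounds on $s$ differ by a factor $L^{2/3}$, which we have not removed. The proof uses continuity of the Lasso in the data, so it does not cover unpenalized refitting after selection.

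# Appendix

## A Proof of the Main Results

Except in the proof of Theorem 5.1, Assumptions 1–3 are in force and $n$ is large. We repeatedly use $n^{-1/2}\le\rho\le1$ and $s\zeta^2/n\le\rho^2$.

We need two consequences of Bernstein's inequality. Let $\mathcal F$ contain at most $e^{CsL}$ functions, and let $n/2\le t\le n$. Then
$$\Big\|\max_{f\in\mathcal F}|(\mathbb P_t-\mathbb E)f|\Big\|_2\lesssim\begin{cases}\nu a+Ma^2&\text{if }\|f\|_2\le\nu\text{ and }\|f\|_\infty\le M\text{ on }\mathcal F,\\ \nu a&\text{if }\|f\|_q\le q\nu\text{ on }\mathcal F\text{ for all }q\ge2.\end{cases}\tag{A.1}$$
By *the grid* we mean the vectors in $[-1,1]^p$ with $O(s)$ nonzero entries, each a multiple of $n^{-4}$. It has $e^{O(sL)}$ elements.

Put $\hat\delta=\hat\beta-\beta$ and
$$e_\delta=\Lambda(Z'\beta+Z'\delta)-\Lambda(Z'\beta)-\omega Z'\delta.$$
Then $e_\delta=0$ in the linear case, and $|e_\delta|\le(Z'\delta)^2$ in the logistic case. Define $U_j=Q(\omega Z_j)$. By (2.1), the vector $U=U(W)$ satisfies
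$$\mathbb EU=0,\qquad |U|_\infty\lesssim\zeta,\qquad \|U'v\|_2\lesssim|v|.\tag{A.2}$$

**Lemma A.1.** *$|\hat\delta|_0=O_p(s)$, and $|\hat\delta|+\|\hat\mu-\mu\|_n+\|\hat\mu-\mu\|_2=O_p(a)$.*

We compare $\hat\delta$ with a map of the score alone. Let $\Pi$ be the coordinatewise projection onto $\mathcal B$. For $g\in\mathbb R^p$, define
$$\delta(g)=\arg\min_\delta\ \tfrac12\delta'\Sigma\delta-\delta'(\mathbb E[rZ]+\Pi g)+\sum_j\lambda_j|\beta_j+\delta_j|.$$
For $T\supseteq S$, let $\delta^T(g)$ be the minimizer among vectors supported on $T$. It depends only on the coordinates of $g$ in $T$.

**Lemma A.2.** *There is $h\asymp\lambda/\sqrt s$ such that, for all $g,\tilde g\in\mathbb R^p$:*

1. *$|\delta(g)|\lesssim a$ and $|\delta(g)|_0\lesssim s$.*
2. *$|\delta(g)-\delta(\tilde g)|_1\lesssim s|g-\tilde g|_\infty$. The same holds for $\delta^T$ when $|T|\lesssim s$.*
3. *There is a set $T(g)\supseteq S$ of size $O(s)$ such that $\delta(\tilde g)=\delta^{T(g)}(\tilde g)$ whenever $|\tilde g-g|_\infty\le h$.*

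**Lemma A.3.** *$|\hat\delta-\delta(G)|_1=O_p(\sqrt s\,\rho^2)$.*

Define the response to a perturbation of size $x$ at the point $W$ by
$$R(g,W,x)=U'\{\delta(g+xZ/n)-\delta(g)\}.$$
By Lemma A.2 and (A.2),
$$|R(g,W,x)|\lesssim s\zeta^2|x|/n\le\rho^2|x|.\tag{A.3}$$
Let $O=(W,\varepsilon)$. Let $\tilde\varepsilon$ be a conditionally independent copy of $\varepsilon$ given $W$, and let $u$ be an independent uniform variable on $[0,1]$. Set
$$\psi(g,O)=\mathbb E\Big[\frac{\tilde\varepsilon(\varepsilon-\tilde\varepsilon)}{\sigma^2(W)}R(g,W,u\tilde\varepsilon)\ \Big|\ O\Big],\qquad\bar\psi(g)=\mathbb E\psi(g,O).$$
Assumption 1.1 and (A.3) give $|\psi(g,O)|\lesssim\rho^2(1+|\varepsilon|)$, uniformly in $g$.

**Lemma A.4.** *For every fixed $g$,*
$$\mathbb E\,R(g,W,\varepsilon)=\mathbb E\,\psi(g+\varepsilon Z/n,\,O)-\bar\psi(g).$$

**Lemma A.5.** *For $n/2\le t\le n$, $\ \big\|\sup_g|\mathbb P_t\psi(g,\cdot)-\bar\psi(g)|\big\|_2\lesssim\rho^3$.*

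The next proposition is the main step. It begins with a leave-one-out second-moment calculation, as in stability theory (Bousquet and Elisseeff, 2002). It then averages over nearby sample sizes, which allows lattice-valued errors.

**Proposition A.1.** *$\|(\mathbb P_nU)'\delta(G)\|_2\lesssim\rho^3+\rho^{3/2}n^{-1/4}$.*

**Proof.** In this proof, subscripts index observations. For $t\le n$, put
$$G_t=\frac1n\sum_{i\le t}\varepsilon_iZ_i,\qquad\bar U_t=\frac1n\sum_{i\le t}U_i,\qquad\Delta_t=\bar U_t'\delta(G_t).$$

*Step 1: the effect of one observation.* We have
$$U_t'\delta(G_t)=U_t'\delta(G_{t-1})+R(G_{t-1},W_t,\varepsilon_t).\tag{A.4}$$
Since $U_t$ is independent of $G_{t-1}$, (A.2), (A.3) and Lemma A.2 give $\|U_t'\delta(G_t)\|_2\lesssim\rho$. Next,
$$\Delta_t-\Delta_{t-1}=n^{-1}U_t'\delta(G_t)+\bar U_{t-1}'\{\delta(G_t)-\delta(G_{t-1})\}.$$
The last term is at most $C|\bar U_{t-1}|_\infty\,s\zeta|\varepsilon_t|/n$ in absolute value. Its two random factors are independent, and Hoeffding's inequality bounds the $L^2$ norm of $|\bar U_{t-1}|_\infty$ by $C\zeta\lambda$. Hence
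$$\|\Delta_t-\Delta_{t-1}\|_2\lesssim\frac\rho n+\frac{s\zeta^2\lambda}n\lesssim\frac{\rho^2}{\sqrt n}.\tag{A.5}$$

*Step 2: a telescoping bound.* Let $t\ge n/2$. By exchangeability,
$$\frac nt\,\mathbb E\Delta_t^2=\mathbb E[\Delta_t\,U_t'\delta(G_t)].$$
By Step 1, replacing $\Delta_t$ with $\Delta_{t-1}$ on the right costs $O(\rho^3/\sqrt n)$. The first term of (A.4) then contributes zero, because $\mathbb EU_t=0$. Apply Lemma A.4 to the second term, conditionally on the first $t-1$ observations. With $b_t=\mathbb E[\Delta_t\bar\psi(G_t)]$, this gives
$$\frac nt\,\mathbb E\Delta_t^2=\mathbb E[\Delta_{t-1}\psi(G_t,O_t)]-b_{t-1}+O(\rho^3/\sqrt n).$$
Restoring $\Delta_t$ in the first expectation costs $O(\rho^4/\sqrt n)$. By exchangeability and Lemma A.5,
$$\mathbb E[\Delta_t\psi(G_t,O_t)]=\mathbb E[\Delta_t\,\mathbb P_t\psi(G_t,\cdot)]=b_t+O(\rho^3\|\Delta_t\|_2).$$
Therefore
$$\mathbb E\Delta_t^2\le b_t-b_{t-1}+C\rho^3\|\Delta_t\|_2+C\rho^3/\sqrt n.\tag{A.6}$$

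*Step 3: averaging over the sample size.* Let $\kappa=\lceil1/\rho\rceil\le n/2$, $x=\|\Delta_n\|_2$ and $y=\rho/\sqrt n$. For $n-\kappa\le t\le n$, (A.5) gives $\|\Delta_t-\Delta_n\|_2\lesssim y$. In particular, $|b_t|\lesssim\rho^2(x+y)$. Average (A.6) over $n-\kappa<t\le n$. The differences $b_t-b_{t-1}$ telescope, so
$$x^2\lesssim y^2+\Big(\frac{\rho^2}\kappa+\rho^3\Big)(x+y)+\frac{\rho^3}{\sqrt n}\lesssim\rho^3x+\frac{\rho^3}{\sqrt n}.$$
Solving for $x$ proves the claim. ∎

**Proof of Theorem 3.1.** Since $\hat\mu-\mu=\omega Z'\hat\delta+e_{\hat\delta}-r$,
$$\mathbb P_nQ(\hat\mu-\mu)=(\mathbb P_nU)'\delta(G)+(\mathbb P_nU)'\{\hat\delta-\delta(G)\}-\mathbb P_nQr+\mathbb P_nQe_{\hat\delta}.$$
Proposition A.1 bounds the first term. By Lemma A.3, the second is $O_p(\zeta\lambda\sqrt s\,\rho^2)=O_p(\rho^3)$. By (2.1), the third is $O_p(\rho/\sqrt n)$.

The fourth term arises only in the logistic case. By Lemma A.1, it suffices to bound it uniformly over $|\delta|_0\le Ks$ and $|\delta|\le Ka$, for each fixed $K$. For such $\delta$, the function $Qe_\delta$ has mean zero, and
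$$\|Qe_\delta\|_q\lesssim\|Z'\delta\|_{2q}^2\lesssim qa^2.$$
Also $\|Qe_\delta-Qe_{\tilde\delta}\|_\infty\lesssim\zeta|\delta-\tilde\delta|_1$. Rounding to the grid and applying (A.1) gives the bound $O_p(a^3)$.

Under Assumption 3, both $\rho^3$ and $\rho/\sqrt n$ are $O(\rho^{3/2}n^{-1/4})$. Finally, $\rho^{3/2}n^{-1/4}=(\sqrt n\rho^3)^{1/2}n^{-1/2}=o(n^{-1/2})$. ∎

**Proof of Theorem 3.2.** In Case I,
$$\hat\theta-\theta=\mathbb P_n\varphi+\mathbb P_n[(\hat\alpha-\alpha)\varepsilon]-\mathbb P_n[(\hat\alpha-\alpha)(\hat\mu-\mu)]+\mathbb P_nQ(\hat\mu-\mu).$$
For the second term we condition on $W_1,\dots,W_n$, as in Athey, Imbens and Wager (2018). It has conditional mean zero and conditional variance at most $C\|\hat\alpha-\alpha\|_n^2/n$. The third term is $o_p(a/\sqrt{sL})=o_p(n^{-1/2})$ by the Cauchy–Schwarz inequality. Theorem 3.1 handles the last term.

In Case II, write $\hat\mu=\tilde\theta D+\hat\gamma$. Integrating with $\hat\mu$ held fixed gives $\tilde\theta-\theta=\mathbb E[V(\hat\mu-\mu)]/\mathbb EV^2=O_p(a)$. Thus $\|\hat\gamma-\gamma\|_n=O_p(a)$ and $Q(\hat\mu-\mu)=V(\hat\gamma-\gamma)$. It follows that
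$$\mathbb P_n[\hat VD](\hat\theta-\theta)=\mathbb P_n[V\varepsilon]+\mathbb P_n[(\hat V-V)\varepsilon]-\mathbb P_n[(\hat V-V)(\hat\gamma-\gamma)]-\mathbb P_nQ(\hat\mu-\mu).$$
The same three bounds apply, and $\mathbb P_n[\hat VD]=\mathbb EV^2+o_p(1)$. ∎

**Proof of Theorem 4.1.** By Theorem 3.2, Lyapunov's theorem and Chebyshev's inequality, it suffices to show that $\|\hat\varphi-\varphi\|_n=o_p(1)$. Conditioning on the regressors gives $\|(\hat\alpha-\alpha)\varepsilon\|_n=o_p(1)$, and Lemma A.1 gives $\|\hat\alpha(\hat\mu-\mu)\|_n=o_p(1)$. The analogous bounds with $\hat V$, and consistency of $\hat\theta$, settle Case II.

In Case I, it remains to bound $\|m(\cdot,\hat\mu-\mu)\|_n$. Markov's inequality gives $\|m(\cdot,r)\|_n=O_p(a)$. Let $f_\delta=m(\cdot,\Lambda(Z'\beta+Z'\delta)-\Lambda(Z'\beta))$. If $|\delta|_0\le Ks$ and $|\delta|\le Ka$, then $\|f_\delta\|_2\lesssim\rho$ and $\|f_\delta\|_\infty\lesssim\sqrt s\rho$. Rounding to the grid and applying (A.1) to $f_\delta^2$ gives
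$$\sup_\delta\mathbb P_nf_\delta^2=O_p(\rho^2+\sqrt s\rho^3+s\rho^4).$$
This is $o_p(1)$, because $s\le n\rho^2$ and $n\rho^6\to0$. ∎

**Proof of Theorem 5.1.** *Step 1: the design.* The dictionary is sub-Gaussian and bounded by 2. Let $A=k^{-1/2}\sum_{j\le k}X_j$, and let $\iota$ and $\iota_D$ be the unit vectors with $Z'\iota=A$ and $Z'\iota_D=D$. In a suitable orthonormal basis, $\Sigma$ is the direct sum of an identity matrix and the second-moment matrix of $(1,D,A)$. We have $\operatorname{Var}D=1/4$, $\operatorname{Var}A=2$ and $\operatorname{Cov}(D,A)=1/4$. So the eigenvalues of $\Sigma$ are bounded above and below, and
$$\iota_D'\Sigma^{-1}\iota=-\frac{1/4}{1/2-1/16}=-\frac47.$$
Hoeffding's inequality gives $|G|_\infty\le3\lambda$ w.p.a.1. Assumptions 1, 2 and 4 follow.

*Step 2: the Lasso solution.* From now on, restrict all vectors and matrices to the first $s$ coordinates. The sub-Gaussian covariance bound gives $\|\hat\Sigma-\Sigma\|_{\rm op}=O_p(\sqrt{k/n})$. Consider
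$$\hat\delta=\hat\Sigma^{-1}(G-4\lambda\sqrt k\,\iota),$$
with all remaining coefficients zero. Its norm is $O_p(a)=o_p(1)$. W.p.a.1 the coefficients of $X_1,\dots,X_k$ are therefore positive, and the first-order conditions hold on $S$. The residuals have empirical norm $1+o_p(1)$ and are independent of the remaining regressors. By Hoeffding's inequality, the first-order conditions hold strictly off $S$ w.p.a.1. This vector is thus the unique Lasso solution w.p.a.1.

*Step 3: the remainder.* Let $\bar U=\mathbb P_nU$, so that $|\bar U|=O_p(\sqrt{k/n})$. Conditioning on the regressors shows that $\bar U'\hat\Sigma^{-1}G=O_p(\sqrt k/n)=o_p(n^{-1/2})$. Put $\chi=(ZZ'-\Sigma)\Sigma^{-1}\iota$, which has mean zero and satisfies $\mathbb E|\chi|^2\lesssim k$. Expanding the inverse,
$$\bar U'\hat\Sigma^{-1}\iota=\bar U'\Sigma^{-1}\iota-\frac1{n^2}\sum_{i,l\le n}U_i'\Sigma^{-1}\chi_l+O_p((k/n)^{3/2}).$$
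The first term is $O_p(n^{-1/2})$. The terms with $i\ne l$ form a degenerate U-statistic of order $O_p(\sqrt k/n)$. The diagonal part differs from its mean by $O_p(k/n^{3/2})$. All these errors are $o_p(k/n)$, so
$$\bar U'\hat\delta=\frac{4\lambda\sqrt k}n\{J+o_p(k)\}+o_p(n^{-1/2}),\qquad J=\mathbb E[(U'\Sigma^{-1}Z)(Z'\Sigma^{-1}\iota)].$$

Since $\sum_{j\le k}X_j^2=k+O(1+|A|)$, we have $Z'\Sigma^{-1}Z=k+O(1+A^2)$. In Case I, $U=\iota_D-\alpha Z$ and $\mathbb E[\alpha Z]=\iota_D$, so $J=4k/7+O(1)$. In Case II, $U=V(Z-D\iota_D)$ and $\mathbb E[VZ]=\mathbb E[V^2]\iota_D$, so $J=-(4k/7)\mathbb EV^2+O(1)$. Substitute $\mathbb P_nQ(\hat\mu-\mu)=\bar U'\hat\delta$ into the two exact decompositions in the proof of Theorem 3.2 to obtain the result. ∎

## B Proofs of the Technical Lemmas

**Proof of Lemma A.1.** The argument follows the standard analysis of Bickel, Ritov and Tsybakov (2009). We include it to show that it does not need (1.1).

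Let $N(v)=|v|+|v|_1/\sqrt s$. Sorting the coordinates by size writes any $v$ as a sum of $s$-sparse vectors whose norms add to at most $N(v)$. By Assumption 2.1, uniformly in $v$ and $w$,
$$|v'(\hat\Sigma-\Sigma)w|\le O_p(\rho)N(v)N(w),\qquad\|Z'v\|_n\le C|v|+o_p(1)N(v).\tag{B.1}$$
In the logistic case we also have, uniformly in $v$,
$$\mathbb P_n|Z'v|^3\le O_p(1)N(v)^3.\tag{B.2}$$
Indeed, for a unit vector $v$, the variable $|Z'v|$ is stochastically dominated by $C(1+|\eta|)$ with $\eta$ standard normal. Gaussian concentration gives $(\sum_i|Z_i'v|^3)^{1/3}\le C(n^{1/3}+x)$ with probability at least $1-e^{-x^2/2}$. Take $x=C\sqrt{sL}$ and a union bound over $1/2$-nets of the $s$-dimensional coordinate spheres. This bounds $\mathbb P_n|Z'v|^3$ by $C(1+\sqrt n\,a^3)=O(1)$ for all $s$-sparse unit vectors, w.p.a.1. The triangle inequality gives (B.2).

Define $\mathcal M(\delta)=\mathbb P_n[\{\Lambda(Z'\beta+Z'\delta)-\Lambda(Z'\beta)\}Z'\delta]\ge0$. W.p.a.1, $\hat\lambda_j-|G_j|\ge c_1\lambda$ for all $j\notin S$, where $c_1=c^2/2$. Multiplying the first-order condition by $\hat\delta$ gives
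$$\mathcal M(\hat\delta)+c_1\lambda|\hat\delta_{S^c}|_1\le Ca|\hat\delta|+\|r\|_n\|Z'\hat\delta\|_n.$$
Since $\|r\|_n=O_p(a)$, (B.1) implies $N(\hat\delta)\le O_p(1)|\hat\delta|$ and $\mathcal M(\hat\delta)\le O_p(a)|\hat\delta|$.

Let $\tau=\min\{1,\sqrt a/|\hat\delta|\}$. Monotonicity of $\Lambda$ gives $\mathcal M(\tau\hat\delta)\le\tau\mathcal M(\hat\delta)$. By (B.1), (B.2) and the bound on $e_\delta$,
$$\mathcal M(\tau\hat\delta)\ge(c-o_p(1))|\tau\hat\delta|^2.$$
Hence $|\tau\hat\delta|=O_p(a)$, and so $\tau=1$ w.p.a.1. The bounds on $\hat\mu-\mu$ follow because $\Lambda$ is Lipschitz.

Let $\hat s$ be the number of selected coordinates outside $S$. Each satisfies $|\mathbb P_n[Z_j(\mu-\hat\mu)]|\ge c_1\lambda$. Sum these inequalities and apply (B.1) to the corresponding sign vector. This gives
$$c_1\lambda\hat s\le O_p(a)\{\sqrt{\hat s}+o_p(1)\hat s/\sqrt s\},$$
so $\hat s=O_p(s)$. ∎

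**Proof of Lemma A.2.** Assumption 1 gives $|\mathbb E[rZ]|\lesssim a$. Multiply the first-order condition by $\delta(g)$ and use $\Pi g\in\mathcal B$. This gives $\delta(g)'\Sigma\delta(g)\lesssim a|\delta(g)|$, so $|\delta(g)|\lesssim a$.

Put $y(g)=\mathbb E[rZ]-\Sigma\delta(g)$, which also has norm $O(a)$. If $j\notin S$ and $\delta_j(g)\ne0$, then $|y_j(g)+(\Pi g)_j|=\lambda_j$, and therefore
$$|y_j(g)|\ge c^2\lambda.\tag{B.3}$$
The set $T(g)=S\cup\{j:|y_j(g)|\ge c^2\lambda/2\}$ contains the support of $\delta(g)$. Its size is at most $s+Ca^2/\lambda^2\lesssim s$. This proves part 1.

Let $d=\delta(g)-\delta(\tilde g)$. Monotonicity of subgradients gives
$$c|d|^2\le d'(\Pi g-\Pi\tilde g)\le|d|_1|g-\tilde g|_\infty.$$
Since $|d|_0\lesssim s$, we obtain $|d|\lesssim\sqrt s\,|g-\tilde g|_\infty$, and part 2 follows. The same argument applies to $\delta^T$.

Take $h=c_2\lambda/\sqrt s$ with $c_2$ small. If $|\tilde g-g|_\infty\le h$, then $|y(\tilde g)-y(g)|\le c^2\lambda/2$. By (B.3), $\delta(\tilde g)$ is supported on $T(g)$. It therefore equals $\delta^{T(g)}(\tilde g)$. ∎

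**Proof of Lemma A.3.** Work on the event $G\in\mathcal B$, and put $d=\hat\delta-\delta(G)$. Subtract the two first-order conditions and multiply by $d$. By monotonicity of subgradients,
$$d'\Sigma d\le|d|_1\Big\{|(\mathbb P_n-\mathbb E)[rZ]|_\infty+\max_j|\hat\lambda_j-\lambda_j|\Big\}+|d'(\hat\Sigma-\Sigma)\hat\delta|+|\mathbb P_n[e_{\hat\delta}Z'd]|.$$
By Bernstein's inequality and Assumption 2.2, the term in braces is $O_p(\zeta a\lambda+\zeta\lambda^2+\rho\lambda)=O_p(\rho\lambda)$. Both $d$ and $\hat\delta$ have $O_p(s)$ nonzero entries. By (B.1), the second term is at most $O_p(\rho a)|d|$. By (B.2) and Hölder's inequality, the third is at most $O_p(a^2)|d|$. Hence $|d|=O_p(\rho^2)$ and $|d|_1=O_p(\sqrt s\,\rho^2)$. ∎

**Proof of Lemma A.4.** We use antisymmetry, as in the method of exchangeable pairs (Stein, 1986). Condition on $W$, and put $H(x)=R(g,W,x)$ and $I(x)=\int_0^xH$. Then
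$$\tilde\varepsilon\int_0^1\{H(\varepsilon+u\tilde\varepsilon)-H(u\tilde\varepsilon)\}\,du=I(\varepsilon+\tilde\varepsilon)-I(\varepsilon)-I(\tilde\varepsilon).$$
The right side is symmetric in $(\varepsilon,\tilde\varepsilon)$, so its product with $\varepsilon-\tilde\varepsilon$ has conditional mean zero. Integrability follows from (A.3). Since $\mathbb E[\tilde\varepsilon|W]=0$, we also have
$$\mathbb E[\tilde\varepsilon(\varepsilon-\tilde\varepsilon)H(\varepsilon)|W]=-\sigma^2(W)\,\mathbb E[H(\varepsilon)|W].$$
Combining the two facts,
$$\mathbb E[H(\varepsilon)|W]=\mathbb E\Big[\frac{\tilde\varepsilon(\varepsilon-\tilde\varepsilon)}{\sigma^2(W)}\{H(\varepsilon+u\tilde\varepsilon)-H(\varepsilon)-H(u\tilde\varepsilon)\}\ \Big|\ W\Big].$$
The claim follows from $H(\varepsilon+x)-H(\varepsilon)=R(g+\varepsilon Z/n,W,x)$. ∎

**Proof of Lemma A.5.** Let $M=c_2/\rho$, so that $M\zeta/n\le h$. Define $\psi^M$ like $\psi$, with the indicator of $\{|\varepsilon|\le M,\ |\tilde\varepsilon|\le M\}$ inserted inside the conditional expectation. The indicator of the complementary event is at most $(|\varepsilon|+|\tilde\varepsilon|)/M$. By (A.3) and Assumption 1.1,
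$$\sup_g|\psi(g,O)-\psi^M(g,O)|\lesssim\rho^3(1+\varepsilon^2).$$
This envelope has $L^2$ norm $O(\rho^3)$, so it suffices to treat $\psi^M$.

The function $\psi^M(g,\cdot)$ evaluates $\delta$ only within distance $h$ of $g$ in the maximum norm. By Lemma A.2, we may replace $\delta$ with $\delta^T$ for $T=T(g)$. The resulting function depends on $g$ only through its coordinates in $T$. Since $\mathcal B\subset[-C\lambda,C\lambda]^p$ and $C\lambda+h\le1$, truncating these coordinates to $[-1,1]$ changes nothing.

By Lemma A.2, the function is Lipschitz in these coordinates, with constant $C(1+M)\zeta s\lesssim n^2$. Rounding them to the grid therefore changes it by $O(n^{-2})=O(\rho^3)$. Over all sets $T$ of size $O(s)$, this leaves $e^{O(sL)}$ functions. Each has $L^2$ norm $O(\rho^2)$ and supremum norm $O(\rho^2(1+M))=O(\rho)$. By (A.1), their maximal deviation has $L^2$ norm $O(\rho^2a+\rho a^2)=O(\rho^3)$. ∎
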